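\documentclass[letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\bF}{\mathbf F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}

\title[Anisotropic minimal surfaces of large area]{Existence of anisotropic minimal surfaces with arbitrarily large area}
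\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every smooth even elliptic integrand on a closed three-manifold, there are connected smooth embedded anisotropic minimal surfaces of arbitrarily large area. The integrand need not be generic, pinched, or close to the area. In particular, the result holds in every closed Finsler three-manifold. The proof is organized around the decomposition into weakly Frankel, weak core and accumulating cases that Stevens and Sun introduced for the area functional. We add a compactness theorem that needs no density bound, a multiparameter min-max scheme, and a way to cut off a Cantor set of stable surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Anisotropic minimal surfaces are the critical points of energies
\[
\bF(\Sigma)=\int_\Sigma F(x,\nu),
\]
where $\nu$ is the unit normal. They describe interfaces in crystals, and they are the minimal surfaces of Finsler geometry. Allard \cite{Al2} conjectured that every closed manifold contains one, and this was proved by De Philippis--De Rosa--Li \cite{DDL}.

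For the area functional one knows much more. Song \cite{So} proved Yau's conjecture that there are infinitely many minimal hypersurfaces, in dimensions $3$ to $7$. Stevens--Sun \cite{StS} then showed that their areas are unbounded, unless the stable ones contain a Cantor set of a special kind. This paper proves the unboundedness for all elliptic integrands in dimension three, with no exceptional case. Throughout, $M$ is a closed connected three-manifold, and integrands are smooth and even.

\begin{theorem}\label{thm:main}
For every elliptic integrand $F$ on $M$, there are closed, connected, smooth, embedded $F$-minimal surfaces of arbitrarily large area.
\end{theorem}

\begin{corollary}\label{cor:finsler}
Every closed Finsler three-manifold, reversible or not, contains closed connected embedded surfaces of arbitrarily large area which are minimal for the Holmes--Thompson area.
\end{corollary}

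The main analytic difficulty is that the monotonicity formula is special to the area \cite{Al1}. A sequence of surfaces with bounded area could therefore pile up more and more sheets near a point. We show that an index bound prevents this.

\begin{theorem}\label{thm:index}
Let $\Sigma_k\subset M$ be closed embedded $F$-minimal surfaces with bounded area and bounded Morse index. Then a subsequence converges as varifolds, and smoothly away from finitely many points, to a closed smooth embedded $F$-minimal surface with integer multiplicities. Every component of multiplicity at least two is stable.
\end{theorem}

Stability and index of a one-sided surface always refer to its two-sided double cover.

\subsection*{Anisotropic min-max theory}
De Philippis--De Rosa \cite{DD} constructed a min-max surface in $M$ with at most one singular point. That point was removed in \cite{DDL} by a density bound which relies on nested one-parameter sweepouts. Jiao--Zou \cite{JZ} proved index and multiplicity one results in the one-parameter setting.

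With more parameters, the available regularity results restrict the integrand. De Rosa--Halavati--Wang \cite{DHW} removed isolated singularities under pinching assumptions. De Rosa--Halavati \cite{DH} proved an anisotropic Weyl law, and realized all widths by smooth hypersurfaces when $F$ is close to the area and the dimension is at most six.

\subsection*{Large area minimal surfaces}
Large area is a stronger conclusion than the existence of infinitely many surfaces. The min-max widths tend to infinity, but a width may be realized by many small components, or by one component with high multiplicity. For bumpy Riemannian metrics, Chodosh--Mantoulidis \cite{ChM} overcame this using Zhou's multiplicity one theorem \cite{Zh}.

For general metrics, Stevens--Sun classified the sides of a stable hypersurface as contracting, expanding, foliated or accumulating, and cut the manifold along the contracting ones. In the resulting pieces, a width is either the area of one unstable hypersurface or lies in a finite union of arithmetic progressions. Growth estimates exclude the second possibility. This is the idea that we carry over.

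\subsection*{Outline of proof}
We first need min-max surfaces. We use a discrete version of the Almgren--Pitts theory \cite{Pi} in which a set may be changed at will inside a ball of a fixed radius $r$. Its critical sets are exactly minimal outside a bounded number of balls of radius comparable to $r$. We then let $r\to0$.

The compactness theorem needed for this limit rests on the principle that a surface with very many sheets is stable on average. Related uses of the distance between nearby sheets appear in \cite{CM,MPR,Sh,DHW,DH}. We do not compare our widths with the Almgren--Pitts widths, since no comparison is needed.

Now suppose that the areas are bounded. There are three cases.

\subsubsection*{Weakly Frankel case}
No surface has a contracting side. A Lusternik--Schnirelmann count, as in \cite{MN,StS}, contradicts the sublinear growth of the widths.

\subsubsection*{Core case}
We attach cylindrical ends, as in \cite{So}, to a piece with contracting boundary. The widths then have gaps which no finite union of longer progressions can match. This covers the weak cores and the spindles of \cite{StS}.

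\subsubsection*{Accumulating case}
What remains is the Cantor set alternative of \cite{StS}, where the areas of the stable leaves can have dense sums. We run min-max for the minimum of several weighted energies. Each weight charges heavily for crossing a thin slab and gives a discount beyond it. This forces the solution to concentrate near a single leaf, and leaves only one progression.

\subsection*{Organization of the paper}
Section \ref{S:pre} collects preliminaries. Sections \ref{S:cpt} and \ref{S:mm} contain the compactness theorem and the min-max theorem. The three cases are treated in Sections \ref{S:WF}, \ref{S:core} and \ref{S:acc}, and the applications in Section \ref{S:app}. The appendix proves the neighborhood lemma.

\section{Preliminaries}\label{S:pre}

\subsection{Anisotropic minimal surfaces}
Fix a background metric. An \emph{elliptic integrand} is a function $F$ on $T^*M$, smooth and positive off the zero section, such that $F(x,\tau\xi)=|\tau|F(x,\xi)$ and $\Psi=D^2_\xi F(x,\xi)$ is positive definite on $\xi^\perp$. We write $|\Sigma|$ for ordinary area, and say \emph{minimal} for $F$-minimal. Surfaces are embedded, and a \emph{closed minimal surface} is connected unless we say otherwise.

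A \emph{side} of a closed surface $\Gamma$ is a component of its unit normal bundle. We let $a(\Gamma)$ be the energy of a side. It equals $\bF(\Gamma)$ if $\Gamma$ is two-sided and $2\bF(\Gamma)$ otherwise. A minimal surface is \emph{stable in} an open set if the second variation is nonnegative for functions on its unit normal bundle with compact support over that set.

Local computations are made in coordinate charts with the Euclidean metric. With $A$ the second fundamental form, the equation is
\[
H_F:=\tr(\Psi A)+\textstyle\sum_i F_{x_i\xi_i}=0 .
\]
A family of integrands is \emph{bounded} if it is uniformly positive and elliptic, and each derivative $\partial_x^i\partial_\xi^jF$ with $i\le2$ is uniformly bounded on unit covectors. We write $F_k\to F$ for uniform convergence of smooth integrands in a bounded family. The limit may be only $C^{1,1}$ in $x$, in which case its minimal surfaces are $C^{2,\beta}$.

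We use the following standard facts, with constants uniform in a bounded family.

\begin{itemize}
\item The difference of two minimal graphs solves a linear elliptic equation. So the strong maximum principle, the Harnack inequality and the Schauder estimates apply.
\item Stability in an open set implies, for functions $\phi$ on $\Sigma$ with compact support in that set,
\begin{equation}\label{eq:S}
\int_\Sigma|A|^2\phi^2\le C_0\int_\Sigma|\nabla\phi|^2+\phi^2
\end{equation}
(see \cite[Section 2]{DDL}).
\item Let $\cB_t(y)\Subset\Sigma$ be an intrinsic ball with $t\le1$, and let $b$ bound the derivatives of $F$ of order one and two in $x$. By point selection and the Schauder estimates (compare \cite{Wh}), if $\int_{\cB_t(y)}|A|^2$ is small enough then
\begin{equation}\label{eq:eps}
t^2|A|^2(y)\le C\int_{\cB_t(y)}|A|^2+Cb^2t^2 .
\end{equation}
\item In dimension three, the boundary of a set that locally minimizes $\bF$ is smooth \cite{SSA}.
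\end{itemize}

A lower area bound follows from the argument of Heintze--Karcher \cite{HK}.

\begin{lemma}\label{lem:lower}
If $\Sigma$ is minimal and properly embedded in $B_\ell(x)$, with $x\in\Sigma$ and $\ell$ small, then $|\Sigma\cap B_\ell(x)|\ge c\ell^2$.
\end{lemma}
\begin{proof}
Every point of $B_{\ell/3}(x)$ has the form $z+\tau\nu(z)$, where $z$ is a nearest point of $\Sigma$ and $|\tau|\le\ell/3$. The principal curvatures at $z$ satisfy $1+\tau\kappa_i\ge0$. The equation then gives $|\tau\kappa_i|\le C$, so the map $(z,\tau)\mapsto z+\tau\nu$ has bounded Jacobian at such points. By the area formula, $\ell^3\le C\ell\,|\Sigma\cap B_\ell(x)|$.
\end{proof}

In particular, closed minimal surfaces have energy at least some $c_0>0$. Moreover, their varifold convergence implies Hausdorff convergence.

\subsection{Neighborhoods of minimal surfaces}
The next lemma is proved in Appendix \ref{S:nbhd}, as in \cite{So,StS}.

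\begin{lemma}\label{lem:nbhd}
Let $S$ be a side of a closed minimal surface. There is a smooth foliation $\{S_t\}_{|t|<\delta}$ of a neighborhood of $S=S_0$ in $S\times\R$, by normal graphs, such that the mean curvature $H_F$ of $S_t$ is $h(t)$ times a smooth positive function. If $S$ is unstable, we can take $h(t)=-t$. If $S$ is stable, every minimal graph close to $S$ is a leaf.
\end{lemma}

The function $a(t)=\bF(S_t)$ has $a'$ equal to a positive multiple of $h$.

\begin{definition}[\cite{StS}]
The side $S$ is \emph{contracting}, \emph{expanding} or \emph{foliated} if $h>0$, $h<0$ or $h=0$, respectively, on some interval $(0,\eps)$. Otherwise it is \emph{accumulating}. It is \emph{non-monotonic} if $a$ is not weakly monotone on any $(0,\eps)$.
\end{definition}

By the maximum principle, the four types do not depend on the foliation. A side which is not expanding is stable. A \emph{gap} is an interval between two zeros of $h$ on which $h\ne0$. The end of a gap with the smaller energy is contracting on the side facing the gap. So every accumulating side is a limit of surfaces with a contracting side.

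Given a foliation by level sets of $t$, we choose product coordinates $(x,t)$ in which $\partial_t$ is parallel to $D_\xi F(dt)$, and use a product background metric. We call these coordinates \emph{adapted}. In them,
\begin{equation}\label{eq:adapted}
F=f(x,t)\,G,\qquad G(dt)=1,\qquad D_\xi G(dt)=\partial_t,\qquad H_F(S_t)=\partial_tf .
\end{equation}
By convexity, $G(\xi)\ge|\xi_t|$. On a closed minimal surface, $t$ cannot attain its maximum where $\partial_tf>0$, nor its minimum where $\partial_tf<0$. If $t$ attains an extremum on a minimal leaf, the surface is that leaf.

A \emph{region} is a component of the compact manifold obtained by cutting $M$ along finitely many disjoint closed minimal surfaces. Its boundary components are sides. Let $W$ be a region, $S$ a boundary component, and $T=\partial W\setminus S$. For $E\subset W$, put
\[
\mathcal J(E)=\bF(\partial E\cap\Int W)+\bF(S\setminus E)+\bF(T\cap E),
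\]
where the last two terms use traces. The minimizers of $\mathcal J$ form a nonempty compact set. The surface whose energy is counted by a minimizer separates $S$ from $T$. It is a disjoint union of stable closed minimal surfaces, each of which is interior or a component of $\partial W$. This follows from \cite{SSA} and the Hopf lemma: near a point of contact with $\partial W$, the surface is a $C^{1,\beta}$ graph solving an obstacle problem with a minimal obstacle.

\begin{lemma}[cf.\ {\cite[Section 2]{StS}}]\label{lem:minimize}
Suppose that no closed minimal surface in $\Int W$ has a contracting side. If $S$ is not contracting and $\bF(S)\le\bF(T)$, then:
\begin{itemize}
\item $\bF(S)=\bF(T)$;
\item no component of $\partial W$ is expanding;
\item some component of $T$ is not contracting.
\end{itemize}
\end{lemma}
\begin{proof}
No side in $W$ is accumulating. A minimizer $E\ne\emptyset,W$ has an interior boundary component. Its sides are not expanding, so both are foliated. Hence there are both smaller and larger minimizers, different from $\emptyset$ and $W$.

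A minimizer of least volume is therefore $\emptyset$ or $W$. Since $\mathcal J(\emptyset)\le\mathcal J(W)$, it is $\emptyset$. So $S$ is not expanding. It is thus foliated, and thin collars of $S$ are minimizers.

No minimizer other than $W$ has the largest volume among such minimizers. By compactness, there are minimizers $E_i\neq W$ converging to $W$. Then $W$ is a minimizer, which gives the first two claims. The interior boundaries of the $E_i$ converge into $T$, which gives the third.
\end{proof}

\begin{corollary}\label{cor:frankel}
Let $U$ be a region with contracting, possibly empty, boundary, in whose interior no surface has a contracting side.
\begin{enumerate}
\item Disjoint closed minimal surfaces $\Gamma,\Gamma'\subset\Int U$ are stable, and $a(\Gamma)=a(\Gamma')$.
\item For each such $\Gamma$, $a(\Gamma)$ exceeds the energy of every component of $\partial U$.
\end{enumerate}
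\end{corollary}
\begin{proof}
For (1), cut along both surfaces, take a piece adjacent to both, and apply Lemma \ref{lem:minimize} to the smaller side. For (2), cut along $\Gamma$ and take the piece containing a given component $T_0$ of $\partial U$. If $a(\Gamma)\le\bF(T_0)$, the lemma gives $T=T_0$ and shows that $T_0$ is not contracting.
\end{proof}

\section{Compactness}\label{S:cpt}

Open sets $O_1,\dots,O_N$ are \emph{$\rho$-separated} if
\[
\dist(O_i,O_j)>\min(\diam O_i,\diam O_j)+\rho\qquad(i\ne j).
\]
A surface is \emph{$(N,\rho)$-stable} in $O$ if it is stable in at least one of any $N$ $\rho$-separated open subsets of $O$.

\begin{theorem}\label{thm:cpt}
Let $\Omega$ be a compact three-manifold, $F_k\to F$ and $\rho_k\to0$. Let $O_k$ be $\Int\Omega$ with at most $N$ closed balls of radius $\rho_k$ removed. Let $\Sigma_k$ be $F_k$-minimal, properly embedded in $O_k$, two-sided in coordinate balls, and contained in a fixed compact subset of $\Int\Omega$. Assume that $\Sigma_k$ is $(N,\rho_k)$-stable in $O_k$, and that
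\[
|\Sigma_k|\le\Lambda,\qquad|\Sigma_k\cap B_{\rho_k}(x)|\le\Lambda\rho_k^2\quad\text{for all }x .
\]
Then a subsequence converges to $\sum m_i\Gamma_i$, where the $\Gamma_i$ are disjoint closed $F$-minimal surfaces. The convergence holds as varifolds, and as $C^2$ graphs away from a finite set.

If $F_k\to F$ smoothly near the limit, then $\bigcup\Gamma_i$ is $(N,0)$-stable, and $\Gamma_i$ is stable whenever $m_i\ge2$.
\end{theorem}

\subsection{Density and mean curvature}
Let $\mu$ be the weight of a $2$-varifold in $\R^3$ with Euclidean mean curvature $H$. We allow $H$ to be a function on the Grassmann bundle, and require it to be perpendicular to the plane. Put $\theta(t)=t^{-2}\mu(B_t)$. Simon's identity \cite[Section 1]{Si} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:M}
\theta(t)\le C\theta(s)+C\int_{B_s}|H|^2\min(1,|x|/t)^2\,d\mu\qquad(t<s).
\end{equation}

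\begin{lemma}\label{lem:hardy}
For every $C_1$ there is $\alpha_0>0$ such that the following holds for $0<\alpha\le\alpha_0$. Suppose that $\mu(B_t)\le Ct^{2-\alpha}$, and that
\[
\int|H|^2\phi^2\,d\mu\le C_1\int|\nabla\phi|^2\,d\mu+C\int\phi^2\,d\mu
\]
for all $\phi$ with compact support in a punctured ball about $0$. Then $H$ represents the first variation across $0$, and $\theta$ is bounded near $0$.
\end{lemma}
\begin{proof}
We have $\int_{B_{2t}\setminus B_t}|H|\le Ct^{1-\alpha}$ and $\mu(B_t)/t\to0$. This gives the first claim, so \eqref{eq:M} holds.

Let $g(t)=\sup_{\tau\le t}\tau^\alpha\theta(\tau)$, which is finite. Take $\phi=\min(1,|x|/t)^\alpha$ times a fixed outer cutoff. This is allowed, since cutting it off at radius $\sigma$ costs $O(\sigma^\alpha)$. We have
\[
\int_{B_t}|\nabla\phi|^2\,d\mu\le\alpha^2t^{-2\alpha}\int_{B_t}|x|^{2\alpha-2}\,d\mu\le2\alpha\,t^{-\alpha}g(t).
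\]
By \eqref{eq:M}, $t^\alpha\theta(t)\le Ct^\alpha+C_2\alpha g(t)$, where $C_2$ depends only on $C_1$. If $C_2\alpha\le1/2$, taking suprema gives $g(t)\le2Ct^\alpha$.
\end{proof}

\subsection{Surfaces with many sheets}

\begin{proposition}\label{prop:sheets}
Let $O\subset\R^3$ be open, and let $F_k$ be a bounded family whose first and second $x$-derivatives tend to zero. Let $\Sigma_k$ be two-sided, $F_k$-minimal and properly embedded in $O$, with area locally $O(\Theta_k)$, where $\Theta_k\to\infty$. Suppose that every point has a neighborhood in which $\Sigma_k$ is stable for all large $k$. Then for $\phi\in C^1_c(O)$,
\[
\int_{\Sigma_k}|A|^2\phi^2\le C_1\int_{\Sigma_k}|\nabla\phi|^2+o(\Theta_k),
\]
where $C_1$ depends only on the ellipticity constants.
\end{proposition}
\begin{proof}
Drop the index $k$, and work in a fixed compact neighborhood of the support of $\phi$. By a partition of unity, \eqref{eq:S} holds there with a larger constant. In particular, $\int|A|^2\le C\Theta$. Fix small $t$ and $\delta$, and then take $k$ large. Constants $C$ do not depend on $t$, $\delta$ or $k$. Let $d$ be the intrinsic distance.

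\emph{Step 1: Exceptional points.}
Let $Y_1$ be a maximal $t$-separated subset, with respect to $d$, of $\{|A|>10^{-4}/t\}$. By \eqref{eq:eps}, $\#Y_1\le C\Theta$. Through each point of
\[
\Sigma'=\{d(\cdot,Y_1)>50t\}
\]
passes a nearly flat disc of radius $40t$ in $\Sigma$. Call $x$ \emph{remote} if $d(x,Y_1)>100t$. A remote point $x$ \emph{sees} $y\in\R^3$ if some path of length at most $4t$ from $x$ to $y$ meets $\Sigma'$ only at $x$.

For fixed $y$, consider the components of $\Sigma\cap B_{10t}(y)$ containing a point that sees $y$. They are disjoint nearly flat discs in $\Sigma'$. Their number is bounded by an absolute constant. Otherwise three would be nearly parallel, and the middle one would block the path from one of the other two.

Let $Y_2$ be a $\delta t$-net in the ambient compact set, of size independent of $k$. Let $Y_3$ be a maximal $t$-separated set of remote points that see a point of $Y_1\cup Y_2$. Then $Y=Y_1\cup Y_3$ has at most $C\Theta$ points for large $k$.

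\emph{Step 2: The next sheet.}
Suppose that $d(x,Y)>101t$. Then $x$ is remote and sees no point of $Y_1\cup Y_2$. Join $x$ to $x+3\delta t\,\nu(x)$, and then to a point of $Y_2$ within distance $\delta t$. This path meets $\Sigma'$ at a point other than $x$. The flat disc through that point is disjoint from the one through $x$, so it is nearly parallel to it and crosses the normal ray.

Hence the normal ray from $x$ first meets $\Sigma$ at a point $x'$ with $|x'-x|\le5\delta t$. Moreover $d(x',Y_1)>2t$, since otherwise $x$ would see a point of $Y_1$. So $\cB_t(x')$ is a nearly flat disc.

Let $w(x)>0$ be the distance from $x$ to this disc. This defines a smooth function on $\{d(\cdot,Y)>101t\}$. By the Harnack and Schauder estimates, the normals and the second fundamental forms of the two sheets differ by at most $C_tw$. Subtracting their equations gives
\[
|\Div(\Psi\nabla w)+\tr(\Psi A^2)w|\le C_t(\delta+o(1))\,w .
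\]
Multiply by $\zeta^2/w$ and integrate by parts. For $\zeta$ with compact support in $\{d(\cdot,Y)>101t\}$, we obtain
\begin{equation}\label{eq:sep}
\int|A|^2\zeta^2\le C'\int|\nabla\zeta|^2+C_t(\delta+o(1))\int\zeta^2,
\end{equation}
where $C'$ depends only on the ellipticity.

\emph{Step 3: Cutting off.}
We use the inequality of Fiala \cite{Fi},
\[
|\{d(\cdot,Y)<s\}|\le s^2\Big(\pi\,\#Y+\frac12\int|K_\Sigma|\Big)\le Cs^2\Theta,
\]
where $K_\Sigma$ is the Gauss curvature. To check it, use polar coordinates in the Voronoi cell of each $y\in Y$. Along each ray, the Jacobian satisfies $j''=-K_\Sigma j$, so $j(\tau)\le\tau(1+\int|K_\Sigma|j)$. Now integrate.

Let $\chi$ be the logarithmic cutoff which is $0$ where $d(\cdot,Y)\le102t$ and $1$ where $d(\cdot,Y)\ge\sqrt t$. Then
\[
\int|\nabla\chi|^2+(1-\chi)^2\le C\Theta/|\log t| .
\]
Apply \eqref{eq:sep} to $\chi\phi$ and \eqref{eq:S} to $(1-\chi)\phi$. This gives
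\[
\int|A|^2\phi^2\le4C'\int|\nabla\phi|^2+\Big(\frac{C}{|\log t|}+C_t(\delta+o(1))\Big)\Theta .
\]
Let $k\to\infty$, then $\delta\to0$, and then $t\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cpt}}
Small balls about distinct points are separated. So after passing to a subsequence, there is a finite set $Z$, containing the limits of the removed balls, such that every other point has a neighborhood in which $\Sigma_k$ is stable for all large $k$. The same is true after any rescaling in which the removed balls shrink to points. Fix $\alpha$ so that Lemma \ref{lem:hardy} applies with the constants from \eqref{eq:S} and from Proposition \ref{prop:sheets}.

\emph{Step 1: Area growth.} We claim that
\begin{equation}\label{eq:growth}
|\Sigma_k\cap B_s(x)|\le Cs^{2-\alpha}\qquad\text{for }\rho_k\le s\le1 .
\end{equation}
If not, choose $(x_k,s_k)$ to maximize $s^{\alpha-2}|\Sigma_k\cap B_s(x)|$ within a factor of $2$. Put $\Theta_k=s_k^{-2}|\Sigma_k\cap B_{s_k}(x_k)|$. Then $\Theta_k\to\infty$ and $s_k\to0$. A covering argument gives $\Theta_k\le C\Lambda s_k/\rho_k$, so $\rho_k/s_k\to0$.

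Rescale by $1/s_k$ about $x_k$, and divide the varifolds by $\Theta_k$. A subsequence converges to a nonzero varifold in $\R^3$, with
\[
\mu(B_s(y))\le Cs^{2-\alpha}\qquad\text{for all $y$ and }s>0 .
\]
By Proposition \ref{prop:sheets} and lower semicontinuity, $\int|H|^2\phi^2\le2C_1\int|\nabla\phi|^2$ for all $\phi$ supported away from a finite set. By Lemma \ref{lem:hardy}, the density is bounded at the points of this set. So logarithmic cutoffs at those points have arbitrarily small energy. A cutoff at radius $R$ has energy $O(R^{-\alpha})$. Therefore $H=0$. Letting $s\to\infty$ in \eqref{eq:M} gives $\mu=0$, a contradiction.

\emph{Step 2: Convergence away from $Z$.}
Near a point outside $Z$, \eqref{eq:S} bounds the total curvature, and then \eqref{eq:M} bounds the area ratios. A logarithmic cutoff in \eqref{eq:S} makes the total curvature small in small balls, and \eqref{eq:eps} bounds $|A|$. So $\Sigma_k$ subconverges, with finite multiplicity, to a minimal surface $\Gamma$ in $\Omega\setminus Z$. It is embedded by the maximum principle. By \eqref{eq:growth}, no mass is lost at $Z$.

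\emph{Step 3: Removing $Z$.}
Put a point of $Z$ at the origin. Inequality \eqref{eq:S} holds on $\Gamma$ in some punctured ball. Otherwise it would fail in $N$ separated nested annuli, and would then fail there for $\Sigma_k$. By \eqref{eq:growth} and Lemma \ref{lem:hardy}, the area ratios of $\Gamma$ at $0$ are bounded. A logarithmic cutoff gives $\int|A|^2<\infty$, and \eqref{eq:eps} gives $|A|=o(1/|x|)$.

The rest follows White's argument \cite{Wh}. The function $|x|^2$ is strictly convex on $\Gamma$ near $0$. So in a small punctured ball, $\Gamma$ is a finite union of punctured discs, each close at every small scale to a plane through $0$.

On one of them, let $T(\sigma)$ be the integral of $|A|^2$ over $B_\sigma$. The equation gives $|A|^2\le-CK_\Sigma+C$. The integral of $K_\Sigma$ is the signed area of the Gauss image, which is bounded by the squared length of the short curve $\nu(\partial B_\sigma)$. Hence $T\le C\sigma T'+C\sigma^2$, and $T$ decays like a power of $\sigma$.

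By \eqref{eq:eps}, the normal is H\"older continuous at $0$. The disc thus extends to a $C^{1,\beta}$ graph which solves the equation weakly, and so is regular. By the maximum principle, there is only one such disc.

\emph{Step 4: Stability.}
Assume that the convergence of the integrands is smooth. Points have zero capacity in $\Gamma$, so any instability can be detected away from $Z$. It then passes to $\Sigma_k$. This proves that $\Gamma$ is $(N,0)$-stable.

If $m_i\ge2$, consider the difference between the top and bottom sheets over a side of $\Gamma_i\setminus Z$. After normalization, it converges to a positive Jacobi field, as in \cite{Sh}. So $\Gamma_i$ is stable away from $Z$, and hence stable. \qed

\subsection{Admissible varifolds}

\begin{definition}
A varifold $V=\sum m_i\Gamma_i$, where the $\Gamma_i$ are disjoint closed minimal surfaces, is \emph{$N$-admissible} if:
\begin{itemize}
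\item $\bigcup\Gamma_i$ is $(N,0)$-stable;
\item $m_i=1$ whenever $\Gamma_i$ is unstable;
\item $m_i$ is even whenever $\Gamma_i$ is one-sided.
\end{itemize}
\end{definition}

Note that $m_i\bF(\Gamma_i)$ is then an integer multiple of $a(\Gamma_i)$.

\begin{corollary}\label{cor:adm}
Let $F_k\to F$, and let $V_k$ be $N$-admissible for $F_k$, with bounded mass and with support in a fixed compact subset of $\Int\Omega$. Then a subsequence converges, with Hausdorff convergence of supports, to a sum $V$ of disjoint closed minimal surfaces with multiplicities. If $F_k\to F$ smoothly near its support, then $V$ is $N$-admissible.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:lower}, $\sum m_i$ is bounded. Apply Theorem \ref{thm:cpt} to the supports, with no balls removed and $\rho_k$ sufficiently small. A component of $V$ with multiplicity at least two is covered by several sheets or is a limit of stable surfaces, so it is stable. A surface covering a one-sided limit an odd number of times is itself one-sided. This gives the parity.
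\end{proof}

\begin{corollary}\label{cor:stable}
The stable closed minimal surfaces with energy at most $\Lambda$ form a compact set. They are all leaves of finitely many of the foliations in Lemma \ref{lem:nbhd}.
\end{corollary}
\begin{proof}
For stable surfaces we can take $Z=\emptyset$ above. A connected embedded surface close to the limit lifts to a graph over a side of the limit. It is a leaf by Lemma \ref{lem:nbhd}.
\end{proof}

\section{Min-max theory}\label{S:mm}

\subsection{Widths}
Let $\Omega$ be a compact three-manifold, possibly with boundary, and let $\cF=\{F^j\}$ be a finite family of integrands. For a set $E$ of finite perimeter, let $\mu_E^j$ be its $F^j$-perimeter measure in $\Int\Omega$.

For each small $r$, fix a partition of unity $\{\phi_i\}$ whose supports have diameter at most $r/10$, with boundedly many meeting any ball of radius $r$. On subdomains we use its restriction. For a probability vector $s$, put $F^s=\sum s_jF^j$ and
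\[
\cE^j(E)=\sum_i\min\Big(r,\int\phi_i\,d\mu^j_E\Big),\qquad\cE^s=\sum_js_j\cE^j .
\]
The truncation will keep energy from hiding in small balls.

A \emph{move} replaces $E$ by $E\triangle D$, where $D$ has finite perimeter and $\diam D\le r$. It changes each $\cE^j$ by at most $Cr$. The changes of energy due to modifications in sets at distance more than $r$ from each other add up.

Let $\cQ$ be the cell complex whose vertices are the sets of finite perimeter, modulo null sets, and whose cells are the cubes with vertices
\[
E\triangle\bigcup_{i\in I}D_i,\qquad I\subset\{1,\dots,n\}.
\]
Here $D_1,\dots,D_n$ are disjoint non-null moves which do not cover $\Omega$. Complementation acts freely on $\cQ$. Let $\lambda\in H^1(\,\cdot\,;\mathbb Z_2)$ be the class of the resulting double cover.

A \emph{$p$-sweepout} is a finite invariant subcomplex on whose quotient $\lambda^p\ne0$. Its $p$-skeleton is again a $p$-sweepout. Any subcomplex that is finite and invariant, and contains the image of an equivariant map from a $p$-sweepout or from $S^p$, is also one. Define
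\[
\hgt(\sigma)=\min_s\max_{E\in\sigma}\cE^s(E),\qquad c_p(r)=\inf_X\max_{\sigma\subset X}\hgt(\sigma),\qquad\omega_p(\Omega,\cF)=\limsup_{r\to0}c_p(r),
\]
where $E$ runs over the vertices of the cube $\sigma$, and $X$ over $p$-sweepouts. The widths are nondecreasing in $p$ and in $\Omega$, and are continuous under uniform convergence of the integrands.

The next two lemmas are versions of estimates of Gromov and Guth \cite{Gu} and of the Lusternik--Schnirelmann inequality (see \cite{MN,So}).

\begin{lemma}\label{lem:upper}
Let $F\in\cF$. Suppose that $\Omega$ is divided into blocks whose boundaries have total energy $B$. Suppose that each block can be cut into arbitrarily small ordered cells so that every initial union of cells has $F$-perimeter at most $b+o(1)$ inside the block. Then $\omega_p\le B+pb$. In particular, $\omega_p\le Cp^{1/3}$.
\end{lemma}
\begin{proof}
List the cells $D_1,\dots,D_n$ block by block. The cube $[-1,1]^n$ has as vertices the unions of cells. Send a polynomial $u$ of degree at most $p$ and of unit norm to the point with coordinates $\max(-1,\min(1,u(i)/\eps))$.

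A nonzero $u$ cannot alternate weakly in sign at $p+2$ points. So for small $\eps$, by compactness, the image lies in faces of dimension at most $p$ whose vertices have at most $p$ sign changes. Such a vertex has perimeter at most $B+p(b+o(1))$. We have constructed an odd map from $S^p$, which proves the first claim.

For the second, subdivide a fixed cubulation into blocks of size $1/m$, and order small cells lexicographically. Then $B\le Cm$ and $b\le C/m^2$. Take $m\approx p^{1/3}$.
\end{proof}

\begin{lemma}\label{lem:LS}
Let $\Omega_1,\dots,\Omega_q\subset\Omega$ be disjoint compact smooth domains. Let $I_l$ be the least relative $F$-perimeter of a set bisecting the volume of $\Omega_l$.
\begin{enumerate}
\item If every $F^j$ equals $F$ on every $\Omega_l$, then $\omega_q(\Omega,\cF)\ge\sum I_l$. If $\Omega_0$ is a further disjoint domain, then $\omega_{p+q}(\Omega,\cF)\ge\omega_p(\Omega_0,\cF)+\sum I_l$.
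\item Suppose that $\cF=\{F^1,\dots,F^q\}$, with $F^j\ge F$ everywhere and $F^j\ge(1+\tau)F$ on $\Omega_j$, where $0<\tau\le1$. Then $\omega_{p+q}(\Omega,\cF)\ge\omega_p(\Omega,\{F\})+\tau\min I_l$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X$ be a nearly optimal $(p+q)$-sweepout of dimension $p+q$. Extend the odd functions $\operatorname{vol}(\Omega_l\cap E)-\operatorname{vol}(\Omega_l\setminus E)$ affinely over cubes. Off their common zero set there is an odd map to $S^{q-1}$, so $\lambda^q=0$ there. Hence the cubes meeting the zero set span a $p$-sweepout $Y$. Its vertices bisect each $\Omega_l$ up to a volume $O(r^3)$.

For such a vertex $E$, call $i$ \emph{light} if $\int\phi_i\,d\mu_E\le r/2$, where $\mu_E$ is the $F$-perimeter measure. There are $O(1/r)$ other indices. Delete from $E$ a ball of radius $r/5$ containing the support of each of them. This adds perimeter $O(r)$ and changes the volume by $O(r^2)$. By compactness in $BV$,
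\[
\sum_{i\text{ light}}\int_{\Omega_l}\phi_i\,d\mu_E\ge I_l-o(1)\qquad(r\to0).
\]
In case (1), map $Y$ to the complex of $\Omega_0$ by restriction. Every $\cE^j$ drops by at least $\sum I_l-o(1)$. In case (2), each $\cE^j(E)$ exceeds the truncated $F$-energy of $E$ by at least $\tau I_j-o(1)$.
\end{proof}

Taking $q$ disjoint balls of radius comparable to $q^{-1/3}$ shows that $\omega_q\to\infty$ for a single integrand.

\subsection{Critical sets}
Fix $p$ and a small $r$, and write $c=c_p(r)$. A set $E$ has a \emph{$\gamma$-descent} for $\cE^s$ in an open set $O$ if the following holds for every $\delta>0$. There is a finite sequence of moves in $O$ along which $\cE^s\le\cE^s(E)+\delta$, and at whose end $\cE^s\le\cE^s(E)-\gamma$.

The next lemma adapts the combinatorial argument of Pitts \cite{Pi}.

\begin{lemma}\label{lem:pitts}
There is $N=N(p)$ such that for every $\gamma>0$ we can find $E$ and $s$ with
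\[
|\cE^s(E)-c|\le\gamma,\qquad\cE^s(E)\le\min_j\cE^j(E)+Cr,
\]
for which $E$ does not have $\gamma$-descents in $N$ sets that are $4r$-separated.
\end{lemma}
\begin{proof}
Let $X$ be a $p$-dimensional $p$-sweepout with heights less than $c+\gamma/4$. Define an equivariant map $R:X\to X$ by sending each cube coordinate $y$ to $\max(0,\min(1,3y-1))$. Every $x\in X$ has a neighborhood which $R$ maps into a single cube. Let $\sigma(x)$ be the smallest such cube.

For each cube choose a vector realizing its height, with the same choice for its complement. Average these vectors by an invariant partition of unity subordinate to the interiors of the sets $R^{-1}(\sigma)$. Vertices of a cube differ by at most $p$ moves. So we obtain a continuous invariant function $s(x)$ such that every vertex $E$ of $\sigma(x)$ satisfies
\[
\cE^{s(x)}(E)\le c+\gamma/4,\qquad\cE^{s(x)}(E)\le\min_j\cE^j(E)+Cr .
\]

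Embed the quotient of $X$ in $\R^{2p+1}$, and take a maximal $\eps$-separated subset. Let $B_a$ and $2B_a$ be the balls of radii $\eps$ and $2\eps$ about its points. Each $2B_a$ meets at most $n_p=9^{2p+1}$ others. Given $\delta>0$, take $\eps$ small. Then for each $a$ there is $x_a$ such that, on a lift of $2B_a$, the map $R$ takes values in $\sigma_a=\sigma(x_a)$ and $s$ is within $\delta$ of $s_a=s(x_a)$.

Call $a$ \emph{high} if $\sigma_a$ has a vertex $E_a$ with $\cE^{s_a}(E_a)>c-\gamma/2$. Put $N=p+n_p+1$ and suppose that the lemma fails. Then each high $a$ has a list of $N$ separated sets in which $E_a$ has $\gamma$-descents. Each of the at most $p$ moves of $\sigma_a$ is within distance $r$ of at most one set in the list. Discard those sets.

We now select one set $O_a$ for each high $a$. Among all sets remaining in the unassigned lists, select one of least diameter. From each unassigned list $b$ with $2B_b\cap2B_a\neq\emptyset$, discard the sets within distance $r$ of it. By separation, this removes at most one set from each such list. Repeat. No list is exhausted.

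Choose continuous functions $\chi_a$ with values in $[0,1]$, equal to $1$ on $B_a$ and supported in $2B_a$. For $x\in X$, modify $R(x)$ by running the descent in $O_a$ up to the fraction $\chi_a(x)$ of its length, for every high $a$. A partially completed move is read as a cube coordinate. The descents in use at $x$ are at distance more than $r$ from each other and from the moves of the cube carrying $R(x)$. So this defines a continuous equivariant map $X\to\cQ$, and the changes of energy add.

Each $x$ lies over some $B_a$. If $a$ is high, its descent is complete at $x$. If not, the vertices of $\sigma_a$ have energy at most $c-\gamma/2$ to begin with. Since the $\cE^j$ are mutually comparable, replacing $s_b$ by $s(x)$ costs $O(\delta)$. So every vertex of the cube carrying the image of $x$ has $\cE^{s(x)}\le c-\gamma/2+C\delta$. For small $\delta$, this contradicts the definition of $c$.
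\end{proof}

\begin{proposition}\label{prop:approx}
Let $\rho=20r$. There are a vector $s$, a set $Z$ of at most $N$ points, and a set $E$ which minimizes the relative $F^s$-perimeter in each ball of radius $r/4$ centered outside $B_\rho(Z)$. The surface $\Sigma=\partial E\cap\Int\Omega\setminus\overline{B}_\rho(Z)$ is smooth, $F^s$-minimal and $(N,\rho)$-stable, and
\[
\bF^s(\Sigma)=c+O(r),\qquad\bF^j(\Sigma)\ge c-O(r)\quad\text{for all }j .
\]
\end{proposition}
\begin{proof}
Take $E_l$ and $s_l\to s$ from Lemma \ref{lem:pitts}, with $\gamma_l\to0$. Call $y$ \emph{bad} for $E_l$ if one move in $B_{r/2}(y)$ lowers $\cE^{s_l}$ by at least $\gamma_l$. There cannot be $N$ bad points at mutual distances greater than $10r$. So along a subsequence, all bad points lie in $B_{11r}(Z)$ for a fixed $Z$.

Suppose that $\int\phi_i\,d\mu^j_{E_l}\ge r/2$ for some $j$. Deleting a ball of radius $r/5$ which contains the support of $\phi_i$ then gains at least $c'r-Cr^2$, for some $c'>0$. So all points of that support are bad. Hence no term of $\cE^j(E_l)$ is truncated outside $B_{12r}(Z)$. For a modification of $E_l$ there, the change in $\cE^{s_l}$ is at most the change in perimeter.

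It follows that $E_l$ minimizes perimeter up to an error $\gamma_l$ in each ball of radius $r/2$ centered outside $B_{13r}(Z)$. By the usual comparison argument, $E_l$ subconverges there to a local minimizer $E$, with convergence of the perimeter measures. By Reshetnyak's theorem, the boundaries converge as varifolds. The boundary of $E$ is smooth by \cite{SSA}. Only boundedly many terms of $\cE^j$ involve $B_{2\rho}(Z)$, and each is at most $r$. This proves the energy estimates.

Suppose that $\Sigma$ is unstable in an open set $O$. Let $\psi_\tau$ be the flow of a vector field supported in $O$ with negative second variation. By varifold convergence, the perimeter of $\psi_\tau(E_l)$ is uniformly concave in $\tau$ on a fixed interval about $0$, for large $l$. In one of the two directions it therefore decreases monotonically, by a fixed amount.

A diffeomorphism close to the identity is a product of boundedly many diffeomorphisms, each close to the identity and supported in a set of diameter at most $r$. So this path gives a $\gamma$-descent in $O$, with $\gamma$ independent of $l$. By Lemma \ref{lem:pitts}, this cannot happen in $N$ separated sets.
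\end{proof}

\begin{theorem}\label{thm:mm}
Let $\Omega$ be closed. For every $p$ there are a vector $s$ and a varifold $V$, which is $N(p)$-admissible for $F^s$, such that
\[
\bF^s(V)=\min_j\bF^j(V)=\omega_p(\Omega,\cF).
\]
\end{theorem}
\begin{proof}
Take $r\to0$ so that $c_p(r)\to\omega_p$, and apply Theorem \ref{thm:cpt} to the surfaces of Proposition \ref{prop:approx}. Local minimality gives the area bound at scale $\rho$. These surfaces bound, so a component covered an odd number of times is two-sided.
\end{proof}

The proof also works when $\partial\Omega\ne\emptyset$, provided that $\Sigma$ splits into two unions of components: one in a fixed compact subset of $\Int\Omega$, and one with area tending to zero.

\section{Weakly Frankel manifolds}\label{S:WF}

In Sections \ref{S:WF} to \ref{S:acc} we assume, for a contradiction, that
\begin{equation}\label{eq:H}
\text{every closed minimal surface in $M$ has energy at most $\Lambda$.}
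\end{equation}

\begin{definition}[\cite{StS}]
The pair $(M,F)$ is \emph{weakly Frankel} if no closed minimal surface has a contracting side. A \emph{weak core} is a region with nonempty contracting boundary, in whose interior no closed minimal surface has a contracting side.
\end{definition}

\begin{lemma}\label{lem:values}
Let $U$ be a weak core, or let $U=M$ be weakly Frankel. Then $a(\Gamma)$ takes values in a finite set $\mathcal A$ as $\Gamma$ ranges over the stable surfaces in $\Int U$. An admissible varifold in $\Int U$ with energy greater than $\Lambda$ has only stable components, and its energy lies in $\bigcup_{a\in\mathcal A}a\N$.
\end{lemma}
\begin{proof}
The stable surfaces in $\Int U$ form a compact set, since they cannot approach the contracting boundary. Their sides are expanding or foliated, so $a$ is locally constant on this set. By Corollary \ref{cor:frankel}, an unstable component of an admissible varifold is its only component. It has multiplicity one, and so the energy is at most $\Lambda$. The same corollary shows that stable components share one value of $a$.
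\end{proof}

\begin{theorem}\label{thm:WF}
Under \eqref{eq:H}, the pair $(M,F)$ is not weakly Frankel.
\end{theorem}
\begin{proof}
Suppose that it is, and write $\omega_p=\omega_p(M,\{F\})$. Let $c=\omega_p>\Lambda$ and $q=\lfloor c/c_0\rfloor+1$. We claim that $\omega_{p-q}<c$ if $p>q$.

By Corollary \ref{cor:stable}, each point lies on finitely many stable surfaces. So we can choose $q$ points, no two of which lie on the same stable surface. By compactness, there are disjoint closed balls $B_1,\dots,B_q$ about them such that no stable surface meets two. An admissible varifold of energy $c$ has fewer than $q$ components, all stable. It therefore misses one of the balls.

We perturb the integrand in these balls, in the spirit of \cite{IMN}. Let $\phi_j\ge0$ be smooth, positive exactly in $\Int B_j$, and equal to $1$ on a smaller ball. Let $\omega^\tau$ be the $p$-width of the family $F^j=(1+\tau\phi_j)F$. If $\omega_{p-q}=c$, then Lemma \ref{lem:LS}(2) gives $\omega^\tau>c$. Also $\omega^\tau\to c$ as $\tau\to0$.

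Let $V_\tau$ realize $\omega^\tau$ as in Theorem \ref{thm:mm}. By Corollary \ref{cor:adm}, $V_\tau$ misses one of the balls for small $\tau$. Hence $\min_j\bF^j(V_\tau)=\bF(V_\tau)$, and $V_\tau$ misses $\Int B_j$ whenever $s_j>0$. So $V_\tau$ is admissible for $F$ itself, with energy $\omega^\tau$. By Lemma \ref{lem:values}, $\omega^\tau$ lies in a discrete set. This is impossible, and the claim follows.

Thus each value $c>\Lambda$ is taken by at most $Cc$ widths. By Theorem \ref{thm:mm} and Lemma \ref{lem:values}, at most $C\omega_p$ values in $(\Lambda,\omega_p]$ occur. Since $\omega_p\to\infty$, we get $p\le C+C\omega_p^2$. This contradicts $\omega_p\le Cp^{1/3}$.
\end{proof}

\section{Core manifolds}\label{S:core}

\subsection{Cylindrical ends}
Let $U$ be a region with nonempty contracting boundary. Suppose that its boundary components $S$ have disjoint collars $S\times[0,\delta_S)$, in adapted coordinates that extend slightly beyond both ends, on which $\partial_tf\ge0$. Let $U_0$ be the complement of these collars. Let $a_\partial$ be the largest energy of a boundary component.

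Following Song \cite{So}, put $U_L=U\cup(\partial U\times[-L,0])$. Extend $G$ in \eqref{eq:adapted} smoothly to $t\le0$, by reparametrizing $t$, so that it is independent of $t$ for $t\le-1$. Extend $f$ by $f(x,t)=f(x,0)$. The resulting integrand $F_\infty$ is $C^{1,1}$ in the position variable, and all leaves with $t\le0$ are minimal for it.

Choose a smooth nondecreasing function $\beta\ge0$ which is constant for $t\le0$ and equal to $t$ for $t\ge1$. Choose a smooth $\eta\geq0$, bounded together with its derivatives, with $\eta'<0$ for $t<\delta_S$ and $\eta=0$ for $t\ge\delta_S$. Define $F_k=f_kG$ on each end, where
\[
f_k(x,t)=f\big(x,\beta(kt)/k\big)\,\big(1-\eta(t)/k\big),
\]
and set $F_k=F$ on $U_0$. Then $\partial_tf_k>0$ for $t<\delta_S$. Since $\partial_tf=O(t)$, the family $F_k$ is bounded, and $F_k\to F_\infty$. The convergence is smooth in $\Int U$.

Let $\cW$ be a finite family of smooth positive weights, containing $1$, each of which is constant on each cylinder. Put
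\[
\widetilde\omega_p=\lim_{L\to\infty}\omega_p(U_L,\cW F_\infty).
\]

\begin{proposition}\label{prop:cyl}\leavevmode
\begin{enumerate}
\item $\widetilde\omega_p\le pa_\partial+C$, where $C$ does not depend on $p$ or $\cW$.
\item If all weights equal $1$ on the cylinder over $S$, then $\widetilde\omega_{p+1}\ge\widetilde\omega_p+\bF(S)$.
\item For $L\ge L_0(p,\cW)$ and all large $k$, the conclusion of Theorem \ref{thm:mm} holds for $(U_L,\cW F_k)$, with $V$ supported in $U_{L-1}$.
\item Let $V_k$ be $N$-admissible for $F_k$, supported in $U_{L-1}$, and of bounded mass. Then a subsequence converges to a varifold in $\Int U$ which is $N$-admissible for $F$. Each of its components meets $U_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Apply Lemma \ref{lem:upper}. Divide $U$ into fixed blocks so small that $b\le a_\partial$ for each. Use each cylinder as one more block, and order its cells layer by layer, with very thin layers. An initial union of these cells has perimeter at most $\bF(S)+o(1)$ inside the cylinder.

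(2) By Lemma \ref{lem:LS}(1), it suffices to show that sets $E$ bisecting a product piece $S\times[-\ell,0]$ of the cylinder have perimeter at least $\bF(S)-o(1)$ as $\ell\to\infty$. We may assume that the perimeter is bounded. Let $v(t)$ be the volume fraction of $E$ in the slice at height $t$. The isoperimetric inequality on $S$ bounds $\int\min(v,1-v)\,dt$, while $v$ has average $1/2$. So some slices are nearly full and some are nearly empty. Since $G\ge|\xi_t|$, the perimeter is at least the variation of the function $t\mapsto\int_{E\cap S_t}f$.

(3) Let $\Sigma$ be given by Proposition \ref{prop:approx}. Its area is bounded independently of $L$ and $k$. If $L$ is large, each cylinder contains a unit slab in $\{1-L\le t\le-1\}$ which avoids the removed balls and in which $\Sigma$ has very small area. By Lemma \ref{lem:lower}, $\Sigma$ misses the middle third of that slab. It remains to show that the part of $\Sigma$ beyond it has area $o(1)$ as $r\to0$.

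Let $\chi$ cut off the removed balls at scale $\rho$, and also cut off, inside the empty slab, everything on the side of $U$. The field $X=-\chi\partial_t$ points outward along $\partial U_L$. Its flow can only carry pieces of $\Sigma$ out of $U_L$. So local minimality and a partition of unity show that the first variation along $X$ is nonnegative. It equals a positive constant times
\[
-\int_\Sigma\chi\,(\partial_tf_k)\,G+O(r).
\]
As $\partial_tf_k>0$, the far part has area $O(r)$ for fixed $k$ and $L$.

(4) By the maximum principle, every component of $V_k$ meets $U_0$. Apply Corollary \ref{cor:adm}. Every component of the limit meets $U_0$. If one met $\{t\le0\}$, it would touch a minimal leaf where $t$ is least, and so would be that leaf. Hence the limit lies in $\Int U$.
\end{proof}

\subsection{Cores}

\begin{definition}
A region $U$ with collars as above is a \emph{core} if there is a finite set $\mathcal A\subset(a_\partial,\infty)$ with the following property. Any family of disjoint closed minimal surfaces in $\Int U$, each meeting $U_0$, either is a single unstable surface or has a common value of $a$ in $\mathcal A$.
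\end{definition}

A weak core with thin collars is a core, by Corollary \ref{cor:frankel} and Lemma \ref{lem:values}. The arithmetic in the next proof is due to Song \cite{So}.

\begin{theorem}\label{thm:core}
Under \eqref{eq:H}, there is no core.
\end{theorem}
\begin{proof}
Take $\cW=\{1\}$. By Proposition \ref{prop:cyl}(3) and (4), every $\widetilde\omega_p$ lies in the closed set
\[
[0,\Lambda]\cup\bigcup_{a\in\mathcal A}a\N .
\]
By (1) and (2), the sequence $\widetilde\omega_p-pa_\partial$ is nondecreasing and bounded. So $\widetilde\omega_{p+1}-\widetilde\omega_p\to a_\partial$.

By simultaneous approximation, there are arbitrarily large $x$ within $\eps$ of a multiple of every $a\in\mathcal A$. The interval $(x+\eps,x+\min\mathcal A-\eps)$ then contains no $\widetilde\omega_p$. For small $\eps$ its length exceeds $a_\partial$, a contradiction.
\end{proof}

We need one more source of cores, modeled on the spindles of \cite{StS}. A \emph{plateau} is a closed minimal surface, or a compact connected domain foliated by closed minimal surfaces. Its leaves have a common value $a(P)$. By the strong maximum principle, a closed minimal surface that meets a plateau either is a leaf or meets all of its leaves.

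\begin{lemma}\label{lem:spindle}
Let $U$ have collars as above, and let $P\subset\Int U$ be a plateau with $a(P)>a_\partial$. Suppose that every closed minimal surface in $\Int U$ meeting $U_0$ meets $P$, and that the stable ones among them are leaves of $P$. Suppose also that $P\subset U_0$. Then $U$ is a core.
\end{lemma}
\begin{proof}
Take $\mathcal A=\{a(P)\}$. We only need to exclude two disjoint surfaces $\Gamma_1,\Gamma_2$ which meet $P$ and are not leaves. A path in a leaf joins them. Cut $U$ along both, and take a piece $W$ containing a subpath from a side $S$ of $\Gamma_1$ to a side of $\Gamma_2$.

A minimizer of $\mathcal J$ gives a stable surface which meets this subpath. It is then a leaf of $P$, and so meets both $\Gamma_1$ and $\Gamma_2$. But it either lies in $\Int W$ or is one of the $\Gamma_i$. Both are impossible.
\end{proof}

\section{Accumulating case}\label{S:acc}

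\subsection{Monotonic sides}

\begin{proposition}\label{prop:mono}
Under \eqref{eq:H}, some side is non-monotonic.
\end{proposition}
\begin{proof}
Suppose not. Let $\cC$ be the closure of the set of surfaces with a contracting side. It is compact, and it is nonempty by Theorem \ref{thm:WF}. Let $a^*$ be the maximum of $a$ on $\cC$. We will construct a core.

We use the following cutting procedure. Let $S$ be a contracting or expanding boundary component of a region. Take the finitely many foliations of Corollary \ref{cor:stable} one at a time. Cut along all leaves of the foliation which belong to $\cC$ and lie in the interior of the current region, and keep the piece adjacent to $S$.

By the maximum principle, these leaves stay a positive distance from $S$. Each step adds at most two boundary components, since the leaves are ordered and form a relatively closed set. At the end we have a region $W$, adjacent to $S$, whose interior contains no member of $\cC$.

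\emph{Case 1: some contracting side $T_0$ has energy $a^*$.}
Cut along its surface, and apply the procedure to $T_0$. Every boundary component of $W$ has energy at most $a^*$. If one were not contracting, Lemma \ref{lem:minimize} would give $T=T_0$ and show that $T_0$ is not contracting. So $W$ is a weak core.

\emph{Case 2: every contracting side has energy less than $a^*$.}
Take $\Gamma^*\in\cC$ with $a(\Gamma^*)=a^*$. It has an accumulating side. On that side $a(t)$ is nonincreasing, since otherwise the lower end of a gap would be contracting with energy at least $a^*$.

Let $P$ be the maximal plateau containing $\Gamma^*$, which is closed by Corollary \ref{cor:stable}. It has at most one other outer side $S$. If $S$ exists, then for the same reason it is either expanding, or accumulating with $a(t)$ nonincreasing.

On each accumulating outer side, choose the lower end of a gap close to $P$, and call it a \emph{step}. It is contracting towards $P$ and has energy less than $a^*$. The slab between the step and $P$ is a collar with $\partial_tf\ge0$.

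If the steps are close enough to $P$, then every stable surface which meets $P$ and misses the steps is a leaf of $P$. Otherwise, as the steps approach $P$, a sequence of counterexamples would converge to a stable surface $\Gamma$ meeting $P$. If $\Gamma$ is a leaf of $P$, then so are the counterexamples, by Lemma \ref{lem:nbhd}. If not, $\Gamma$ crosses $\Gamma^*$, and the counterexamples meet the nearby step.

If $P$ has no expanding outer side, let $U$ be the union of $P$ and its collars. Then $U_0=P$, and Lemma \ref{lem:spindle} applies.

If $S$ is expanding, cut along the step and along the surface of $S$, and apply the procedure to $S$. This gives a region $W$. Since $S$ is expanding, Lemma \ref{lem:minimize} shows that $\bF(\partial W\setminus S)<\bF(S)=a^*$. Applied to any other non-contracting boundary component, the lemma would contradict the fact that $S$ is expanding. So the other components are contracting. Likewise $\Int W$ contains no closed minimal surface, as we see by cutting along such a surface and applying the lemma to the piece adjacent to $S$.

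Let $U$ be the union of $W$, $P$ and the collar at the step, with thin collars at its other boundary components. Every closed minimal surface in $\Int U$ that meets $U_0$ meets $P$. Again Lemma \ref{lem:spindle} applies.

In all cases we contradict Theorem \ref{thm:core}.
\end{proof}

\subsection{Non-monotonic sides}
Fix a non-monotonic side $S$, with its foliation and adapted coordinates. Choose $\delta_0$ so small that every stable surface in $S\times[0,\delta_0]$ is a leaf. This is possible by Corollary \ref{cor:stable}.

We first show that near a leaf where $h$ is flat, surfaces of bounded area are nearly horizontal, whatever their index.

\begin{lemma}\label{lem:osc}
If $\delta_0$ is small enough, the following holds. Let $t_1\in[0,\delta_0]$ be a zero of infinite order of $h$. Then every closed minimal surface $\Gamma\subset S\times(0,\delta_0]$ satisfies
\[
\max_\Gamma t-\min_\Gamma t\le\tfrac12\max_\Gamma|t-t_1| .
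\]
\end{lemma}
\begin{proof}
Let $\ell=\max_\Gamma|t-t_1|$, and assume that $\ell>0$. By Taylor's formula, $|\partial_tf|+|\nabla_x\partial_tf|\le C\ell^{20}$ where $|t-t_1|\le\ell$. Here $C$ does not depend on $t_1$.

Write the unit normal as $(\xi',\xi_t)$. By \eqref{eq:adapted} and ellipticity,
\[
F-\xi_tF_{\xi_t}=\xi'\cdot F_{\xi'}\ge c|\xi'|^2,\qquad|\partial_tG|\le C|\xi'|^2 .
\]
The first variation along $(t-t_1)\partial_t$ is the integral of $(t-t_1)\partial_tF+F-\xi_tF_{\xi_t}$, and it vanishes. Using \eqref{eq:H}, we get $\int_\Gamma|\xi'|^2\le C\ell^{20}$ when $\delta_0$ is small.

Put $\sigma=\ell^2$, and let $(x_0,\tau)\in\Gamma$. Let $\phi(t)$ and $\psi(x)$ be cutoffs which equal $1$ within distance $\sigma$ of $\tau$ and of $x_0$, respectively, and vanish beyond distance $2\sigma$. Let $\bar\psi\le C\sigma^2$ be the average of $\psi$ on $S$. Solve
\[
\Div_S\big(f(\cdot,t_1)Y\big)=\psi-\bar\psi,\qquad\|Y\|_{C^1}\le C/\sigma .
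\]
The first variation along $\phi Y$ has integrand $\phi\Div_S(fY)+O(\sigma^{-2}|\xi'|)$. Therefore
\[
\Big|\int_\Gamma\phi\,(\psi-\bar\psi)\Big|\le C\sigma^{-2}\ell^{10}=C\ell^6 .
\]
By Lemma \ref{lem:lower}, $\int_\Gamma\phi\psi\ge c\sigma^2=c\ell^4$. It follows that $\int_\Gamma\phi\ge c$.

So every band of half-width $2\ell^2$ about a value of $t$ on $\Gamma$ carries area at least $c$. If the lemma failed, then since $\Gamma$ is connected there would be at least $c/\ell$ disjoint such bands. This contradicts \eqref{eq:H} when $\delta_0$ is small.
\end{proof}

\begin{proposition}\label{prop:nonmono}
Under \eqref{eq:H}, no side is non-monotonic.
\end{proposition}
\begin{proof}
\emph{Step 1: Choice of a region.}
The function $h$ changes sign infinitely often as $t\to0^+$. So there are $u_1<u_2$ in $(0,\delta_0)$, with zeros of $h$ in that interval on either side of them, such that $h(u_1)>0>h(u_2)$. By Sard's theorem, $a$ has a regular value $a_0$ with
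\[
\max(a(u_1),a(u_2))<a_0<\max_{[u_1,u_2]}a .
\]
The first and last points of $[u_1,u_2]$ where $a=a_0$ lie in gaps. Let $t_0$ be the left end of the first gap, and $t_2$ the right end of the second. Let $t_1$ be the largest number such that $a$ is nondecreasing on $[t_0,t_1]$.

Then $t_0<t_1<t_2$, and the leaf $\Gamma^*=S_{t_1}$ is minimal. The region $U=S\times[t_0,t_2]$ has contracting boundary, and
\[
a_\partial<a_0<a^*:=a(t_1).
\]

Suppose that $a$ is nonincreasing on some $[t_1,t_1+\eps]$. It is not constant there, so we may move $t_2$ to the right end of a gap meeting this interval, and then $a$ is nonincreasing on $[t_1,t_2]$. Use $[t_0,t_1)$ and $(t_1,t_2]$ as collars. Lemma \ref{lem:spindle}, with $P=\Gamma^*$, shows that $U$ is a core. This contradicts Theorem \ref{thm:core}.

Hence $h$ changes sign infinitely often as $t\to t_1^+$, and $t_1$ is a zero of infinite order. We use $[t_0,t_1)$ as the collar at $t_0$, and a thin collar at $t_2$. We continue to write $t$ for the product coordinate on all of $U_L$.

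\emph{Step 2: Walls.}
Fix $p_0\in\N$ and a small $\delta>0$. Put $B=p_0a_\partial+C+1$, with $C$ as in Proposition \ref{prop:cyl}(1), and fix an integer $J>B/c_0$. Choose intervals $[\alpha_j,\beta_j]\subset(t_1,t_1+\delta)$, for $1\le j\le J$, with
\[
h(\alpha_j)>0>h(\beta_j),\qquad4(\beta_j-t_1)<\alpha_{j+1}-t_1 .
\]
We call the corresponding slabs \emph{walls}. By Lemma \ref{lem:osc}, a closed minimal surface in $U$ meets at most one wall. Choose
\[
\alpha_j<\alpha_j'<\alpha_j''<\beta_j''<\beta_j'<\beta_j
\]
so that $h>0$ on $[\alpha_j,\alpha_j'']$ and $h<0$ on $[\beta_j'',\beta_j]$.

Let $v(t)\le1$ be smooth, positive, nonincreasing, and constant for $t\ge t_2$. We choose it to decrease so fast that $\partial_t(vf_k)<0$ for all $t\ge t_1$. Given a large constant $K$, let $w_j(t)$ be a smooth weight such that:
\begin{itemize}
\item $w_j=1$ for $t\le\alpha_j$, and $w_j$ is nondecreasing on $[\alpha_j,\alpha_j']$;
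\item $w_j=K$ on $[\alpha_j',\beta_j']$, and $w_j$ is nonincreasing on $[\beta_j',\beta_j]$;
\item $w_j=\frac{j}{J+1}v$ for $t\ge\beta_j$.
\end{itemize}
Put $w_0=1$ and $\cW=\{w_0,\dots,w_J\}$. On $\{t\ge\beta_j\}$ we have $w_j<w_i$ whenever $i>j$ or $i=0$.

By Lemma \ref{lem:lower}, we can choose $K$ with the following property. A surface which meets $\{\alpha_j''\le t\le\beta_j''\}$, and is minimal and properly embedded in $\{\alpha_j'<t<\beta_j'\}$, has $w_jF$-energy greater than $B$.

\emph{Step 3: The weights do not affect the equation.}
Let $p\le p_0$. For large $L$ and $k$, Proposition \ref{prop:cyl}(3) gives a convex combination $w=\sum s_jw_j$ and a varifold $V_k$ which is admissible for $wF_k$. Write $e_j$ for its $w_jF_k$-energy. Then $\min_je_j$ is the width, which is less than $B$, and $e_j$ equals this minimum whenever $s_j>0$.

We claim that $V_k$ is admissible for $F_k$, and that $e_0$ is the width. This is clear if $s_0=1$. Otherwise, let $j\ge1$ be the least index with $s_j>0$. On $\{t\le\beta_j\}$ we have $w=s_jw_j+1-s_j$, which is constant on $[\alpha_j',\beta_j']$. Since $e_j<B$, the choice of $K$ shows that $V_k$ misses $\{\alpha_j''\le t\le\beta_j''\}$.

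We have $\partial_t(wf)>0$ on $[\alpha_j,\alpha_j'']$, and $\partial_t(wf)<0$ on $[\beta_j'',\beta_j]$. By the maximum principle, $V_k$ misses the whole $j$-th wall.

Nothing lies beyond this wall. If $s_j=1$, this follows from the maximum principle, since $\partial_t(wf_k)<0$ there. If $s_j<1$, there is an index $i>j$ or $i=0$ with $s_i>0$, and then $e_i=e_j$. But $w_i=w_j$ before the wall and $w_i>w_j$ beyond it. So $V_k$ lies in $\{t<\alpha_j\}$, where $w=1$. This proves the claim.

Since $e_0\le e_j$ for every $j$, we also conclude that \emph{$V_k$ has no point beyond any wall that it misses}.

\emph{Step 4: Conclusion.}
By Proposition \ref{prop:cyl}(4), $V_k$ subconverges to an $N(p)$-admissible varifold $V$ in $\Int U$, with energy $\omega_p(U_L,\cW F_\infty)$. Each of its components meets $\{t\ge t_1\}$. There are fewer than $J$ components, and each meets at most one wall. So $V$ misses some wall, and so does $V_k$ for large $k$. By Step 3,
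\[
\operatorname{spt}V\subset\{t\le t_1+\delta\}.
\]

Now let $\delta\to0$, taking $L$ so large that the energy of $V$ is within $\delta$ of $\widetilde\omega_p$. By Corollary \ref{cor:adm}, the varifolds $V$ subconverge. Each component of the limit lies in $\{t\le t_1\}$ and touches $\Gamma^*$, so it equals $\Gamma^*$. Hence, along a subsequence, $\widetilde\omega_p\to m_pa^*$ for each $p\le p_0$, where the $m_p$ are nonnegative integers.

All weights equal $1$ on the cylinder over $S_{t_0}$. By Proposition \ref{prop:cyl}(2), the $m_p$ are strictly increasing. By part (1) of the same proposition,
\[
(p_0-1)a^*\le p_0a_\partial+C .
\]
Since $a^*>a_\partial$ and $C$ does not depend on $p_0$, this fails for large $p_0$.
\end{proof}

\subsection{Proof of main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Area and energy are comparable. So if the areas were bounded, \eqref{eq:H} would hold. Propositions \ref{prop:mono} and \ref{prop:nonmono} would then contradict each other.
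\end{proof}

\section{Applications}\label{S:app}

\begin{proof}[Proof of Corollary \ref{cor:finsler}]
As usual, the unit spheres of the Finsler metric are smooth and strongly convex. Let $B_x^*$ be the dual unit ball. The Holmes--Thompson area element of a plane is a constant times the area of the projection of $B^*_x$ to the dual of that plane. So in coordinates the integrand is
\[
F(x,\xi)=\int_{S^2}|\xi\cdot\theta|\,\varrho(x,\theta)\,d\theta,
\]
where $\varrho$ is a constant multiple of the smooth positive density of the surface area measure of $B_x^*$. This function is smooth and even. At a unit covector $\xi$, its Hessian is $2\int_{S^2\cap\xi^\perp}\theta\otimes\theta\,\varrho$, which is positive definite on $\xi^\perp$. Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
A surface of index less than $N$ is $(N,0)$-stable. Apply Theorem \ref{thm:cpt} with $F_k=F$, no balls removed, and $\rho_k$ sufficiently small.
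\end{proof}

\appendix

\section{The neighborhood lemma}\label{S:nbhd}

\begin{proof}[Proof of Lemma \ref{lem:nbhd}]
For small $u\in C^{2,\beta}(S)$, let $\mathcal H(u)$ be the $L^2$ gradient of the energy of the normal graph of $u$. It is a positive multiple of the mean curvature $H_F$ of that graph. The linearization $\mathcal L=D\mathcal H(0)$ is a self-adjoint elliptic operator. Its least eigenvalue $\lambda_1$ is simple, with a positive eigenfunction $\phi_1$.

If $\lambda_1<0$, take the graphs of $t\phi_1$. They satisfy $\mathcal H(t\phi_1)=t(\lambda_1\phi_1+O(t))$, as required.

If $\lambda_1\ge0$, then $\mathcal L$ is invertible on $\phi_1^\perp$. By the implicit function theorem, the small solutions of $\mathcal H(u)\in\R\phi_1$ form a smooth curve $u_t=t\phi_1+O(t^2)$. Write $\mathcal H(u_t)=h(t)\phi_1$. Since $\partial_tu_t>0$, the graphs of the $u_t$ form a foliation. Every small solution of $\mathcal H(u)=0$ lies on this curve.
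\end{proof}

\end{document}
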